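\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
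\newcommand{\eps}{\varepsilon}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth complex projective variety of dimension at least $4$ with $H^0(T_Y)=H^1(\cO_Y)=0$, for instance any projective irreducible holomorphic symplectic manifold other than a K3 surface. We prove that a connected projective scheme is a connected component of a moduli space of slope stable vector bundles on $Y$ if and only if it can be defined over the smallest algebraically closed field of definition of $Y$. The same holds for the Hilbert scheme of $Y$. In particular, every smooth projective variety over $\overline{\QQ}$ occurs on every such $Y$.
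\end{abstract}

\title[Components of moduli spaces of stable sheaves]{The components of moduli spaces of stable sheaves in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\subsection*{Background}

By a theorem of Mukai \cite{Muk84}, every moduli space of stable sheaves on a K3 surface is smooth and symplectic. It is natural to ask what remains of this when the surface is replaced by an irreducible holomorphic symplectic manifold $Y$ of higher dimension. Here even a single complete component of a moduli space is hard to describe.

Reede and Zhang \cite{RZ19} proposed to find such components by reading a universal family in the opposite direction. They showed that a K3 surface $S$ is a connected component of a moduli space of stable sheaves on $\Hilb^n(S)$, that the analogous statement holds for generalized Kummer varieties, and that any smooth projective variety $X$ of dimension at least $2$ is such a component on $\Hilb^2(X)$. Components parametrizing vector bundles were found in \cite{RZ21a,RZ21b}, and components of iterated Hilbert schemes in \cite{Ree21}. Krug, Reede and Zhang \cite{KRZ24} then gave the first explicit smooth component with non-trivial canonical bundle on an irreducible holomorphic symplectic manifold, namely an abelian surface blown up in one point. In another direction, the theory of modular sheaves leads to moduli spaces which are again symplectic; see \cite{OG26a,OG26b}.

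In each of these results the component is closely tied to the geometry of $Y$. The best known general result is Vakil's Murphy's law \cite{Vak06}: all singularity types over $\ZZ$ occur on moduli spaces of stable sheaves and on Hilbert schemes of projective spaces. This statement is local and holds up to smooth factors, so it gives no information about smooth components.

\subsection*{Main result}

The examples above are partial answers to the following question.

\begin{question}\label{ques}
Let $Y$ be a given smooth projective variety, for instance an irreducible holomorphic symplectic manifold.
\begin{itemize}
\item Which smooth projective varieties are connected components of moduli spaces of stable sheaves on $Y$?
\item More generally, which projective schemes are?
\end{itemize}
\end{question}

There is one evident restriction: the components can be defined over any algebraically closed field over which the polarized variety $Y$ is defined. Let $k_Y\subseteq\CC$ be an algebraically closed field of definition of $Y$ of minimal transcendence degree. (It is the smallest one; see Remark \ref{rem:field}.) We show that in dimension at least $4$ there is usually no other restriction.

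\begin{theorem}[Theorems \ref{thm:hilb}, \ref{thm:bundles}]\label{thm:intro}
Let $Y$ be a smooth projective variety of dimension $d\geq4$ with $H^0(Y,T_Y)=H^1(Y,\cO_Y)=0$, equipped with any polarization. For a connected projective scheme $X$ the following are equivalent:
\begin{enumerate}[(a)]
\item $X$ can be defined over $k_Y$;
\item $X$ is isomorphic to a connected component of $\Hilb(Y)$;
\item $X$ is isomorphic to a connected component of a moduli space of Gieseker semistable sheaves on $Y$;
\item $X$ is isomorphic to such a component which consists of slope stable vector bundles and carries a universal bundle.
\end{enumerate}
\end{theorem}

These are isomorphisms of schemes, so $X$ may be reducible or non-reduced. The hypotheses hold for every $Y$ of dimension at least $4$ with $H^1(\cO_Y)=0$ which has trivial canonical bundle or is of general type. In particular we obtain:

\begin{corollary}\label{cor:ihs}
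Let $Y$ be any projective irreducible holomorphic symplectic manifold of dimension at least $4$. Then every smooth projective variety defined over $\overline\QQ$ is a connected component of a moduli space of slope stable vector bundles on $Y$. Every deformation type of irreducible holomorphic symplectic manifolds, known or not, occurs among these components.
\end{corollary}

The proof has three parts. We first embed $X$ in a linear system of surfaces in $Y$, so that deformations inside $X$ are those whose intersection with a fixed subscheme $C_0$ of codimension $2$ stays flat. The main step is to prevent $C_0$ from moving. We enlarge it to a subscheme $Z$ whose first order deformations all come from derivations of $Y$, regarded as a scheme over $\QQ$. These vanish because $H^0(T_Y)=0$ and $k_Y$ is minimal. Finally we pass from ideal sheaves to vector bundles by taking syzygies.

Several ideas are borrowed. Encoding algebra by incidences goes back to von Staudt and Mn\"ev; see \cite{Vak06,LV13}. The description of $X$ by a rank one condition is the one used by Reineke \cite{Rei13}, and $C_0$ comes from a Bourbaki sequence as in \cite{Rao79}. Earlier work on syzygy bundles is discussed in \S\ref{sec:bundles}.

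Our bundles have large rank, and we do not claim that they are modular. None of the three hypotheses on $Y$ can be dropped from Theorem \ref{thm:intro} (Remark \ref{rem:sharp}). The consequences for the question asked in \cite{RZ19} are given in Remark \ref{rem:RZ}.

The article has four sections. The first part of the proof occupies \S\ref{sec:surfaces}, the second \S\S\ref{sec:der}--\ref{sec:rigid}, and the third \S\ref{sec:bundles}. Throughout, $Y$ is as in Theorem \ref{thm:intro}, we fix a model of $Y$ over $k=k_Y$, and $X$ is a connected projective scheme defined over $k$. Since $H^1(\cO_Y)=0$, all line bundles on $Y$ are defined over $k$. Schemes are over $\CC$, varieties are irreducible, and Artin algebras are local with residue field $\CC$. The word \emph{general} refers to a dense Zariski open set, which may depend on all previous choices. A $\QQ$-subspace which spans a complex vector space is Zariski dense, so general elements can be chosen in it, or in any translate of it.

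\section{Families of complete intersection surfaces}\label{sec:surfaces}

We fix a very ample line bundle $\cO(1)$ with $H^i(\cO(j))=0$ for $i,j>0$. Together with Kodaira vanishing and $H^1(\cO_Y)=0$, this gives
\begin{equation}\label{eqn:van}
H^i(Y,\cO(j))=0\quad\text{for }0<i<d,\text{ unless }j=0\text{ and }i\geq2.
\end{equation}
Let $y_1,\dots,y_d$ be general $k$-rational sections of $\cO(1)$. Then
$$\Gamma=V(y_1,\dots,y_d)\quad\text{and}\quad T=V(y_4,\dots,y_d)$$
are a reduced finite set and a smooth connected threefold. For an integer $s\geq d$, to be chosen in Lemma \ref{lem:Q}, we put $W=\CC[y_1,y_2,y_3]_s\subseteq H^0(\cO_T(s))$. The surfaces
$$S_f=T\cap V(f),\qquad [f]\in\PP(W),$$
form a flat family $\cS\subseteq Y\times\PP(W)$. A \emph{lift} of $S_f$ to an Artin algebra $A$ is a subscheme $S_A=V(t_4,\dots,t_d,g)\subseteq Y_A$, where $t_i\in H^0(\cO(1))\otimes A$ and $g\in H^0(\cO(s))\otimes A$ reduce to $y_i$ and $f$. Lifts are flat over $A$.

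\begin{lemma}\label{lem:lift}
Let $\Phi\subseteq S_f$ be a finite set. Every flat deformation of $S_f\setminus\Phi$ inside $Y\setminus\Phi$ over an Artin algebra is the restriction of a lift.
\end{lemma}

\begin{proof}
Two extensions of a deformation along a small extension of Artin algebras differ by a section of the normal bundle $\cN=\cO_{S_f}(1)^{\oplus d-3}\oplus\cO_{S_f}(s)$ over $S_f\setminus\Phi$. Such a section extends over $\Phi$, since $S_f$ is a Cohen--Macaulay surface. By induction on the length, it therefore suffices to show that $H^0(\cO_Y(j))\to H^0(\cO_{S_f}(j))$ is onto for $j=1,s$. For $1\leq i\leq d-2$, the $i$-th term of the Koszul resolution of $\cO_{S_f}(j)$ is a sum of copies of $\cO(j-i)$ and $\cO(j-i+1-s)$. These can be trivial only for $i=1$, so their $H^i$ vanishes by \eqref{eqn:van}.
\end{proof}

We next encode the equations of $X$ in a sheaf of finite length.

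\begin{lemma}\label{lem:Q}
For a suitable $s$, there are a closed embedding $X\subseteq\PP(W)$ and a coherent sheaf $Q$ with support $\Gamma$, both defined over $k$, with the following property. If $[f]\in X$ and $S_A$ is a lift of $S_f$, then $Q\otimes\cO_{S_A}$ is flat over $A$ if and only if $S_A$ is the pullback of $\cS$ along a morphism $\Spec A\to X$.
\end{lemma}

\begin{proof}
Embed $X$ in some $\PP(U)$ so that it is cut out by quadrics. Under the Veronese embedding, $X$ becomes the scheme of rank one tensors in $\PP(W_0)$, for a subspace $W_0\subseteq\Sym^2U\subseteq\Hom(U^\vee,U)$. Choose $s\geq d$ with $\dim W\geq\dim W_0$, and an identification $W=W_0\oplus W_1$ over $k$. Put $E=U^\vee\oplus\CC\oplus\CC$ and $E'=U\oplus W_1\oplus W_1$, and define
$$\nu:W\longrightarrow\Hom(E,E'),\qquad \nu(w_0+w_1)=w_0\oplus w_1\oplus w_1.$$
This map is injective, and its $2\times2$ minors define the subscheme $X\subseteq\PP(W)$.

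Consider the graded $\CC[y_1,y_2,y_3]$-module
$$Q'=\bigoplus_{j<s}\big(E\otimes\CC[y_1,y_2,y_3]_j\big)\oplus E',$$
where $E'$ has degree $s$, and multiplication into $E'$ is the usual one followed by the map $E\otimes W\to E'$ given by $\nu$. After trivializing $\cO(1)$ near a point of $\Gamma$, the sections $y_1,y_2,y_3$ are local coordinates on $T$, and we regard $Q'$ as a sheaf supported at that point. Let $\Gamma'\subseteq T$ be defined by $\cI_{\Gamma/T}^s$, and put $Q=\cO_{\Gamma'}\oplus Q'$.

Since $\Gamma'\subseteq S_f$, the sheaf $\cO_{\Gamma'}\otimes\cO_{S_A}$ is flat if and only if $\Gamma'_A\subseteq S_A$. The morphism from the blow-up of $T$ in $\Gamma$ to $\PP^2$ given by $y_1,y_2,y_3$ has connected fibers, hence
$$H^0(T,\cI_{\Gamma/T}^j(j))=\CC[y_1,y_2,y_3]_j\quad\text{for all }j\geq 0.$$
By the case $j=1$, a section of $\cO_Y(1)$ vanishing on $\Gamma'$ vanishes on $T$. It then lies in $\langle y_4,\dots,y_d\rangle$ by the Koszul resolution and \eqref{eqn:van}. Together with the case $j=s$, this shows that $\Gamma'_A\subseteq S_A$ if and only if $S_A=T_A\cap V(g)$ for some $g\in W\otimes A$. In that case $Q'\otimes\cO_{S_A}$ is the direct sum of a free $A$-module and $\coker\nu(g)$. As $\nu(f)$ has rank one, this cokernel is flat exactly when the $2\times2$ minors of $\nu(g)$ vanish.
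\end{proof}

We will need subschemes which meet all the surfaces $S_f$ properly.

\begin{lemma}\label{lem:finite}
Let $\cG$ be a coherent sheaf on $Y$ which is locally free of rank $r\geq2$ outside $\Gamma$. For all $m\gg0$, the locus $D(\sigma)\subseteq Y\setminus\Gamma$ where a general map $\sigma:\cO^{\oplus r-1}\to\cG(m)$ drops rank meets every $S_f$ in a finite set.
\end{lemma}

\begin{proof}
Let $n=\dim W$, and choose general divisors $\Pi_1,\dots,\Pi_{3n}\in|\cO_T(s+1)|$. They avoid $\Gamma$, and no four of them meet. They are irreducible of larger degree than $S_f$, so $S_f\cap\bigcup\Pi_i$ is a curve for every $f$. If $D(\sigma)\cap S_f$ is infinite, then it meets each $\Pi_i$, so it contains $n$ distinct points $p_1,\dots,p_n$ of this curve. The possible tuples $([f],p_1,\dots,p_n)$ depend on at most $2n-1$ parameters. For $m\gg0$, the sections of $\cG(m)$ take arbitrary values at any $n$ distinct points of $Y\setminus\Gamma$. Dropping rank at $p_1,\dots,p_n$ is then a condition of codimension $2n$ on $\sigma$.
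\end{proof}

Since $S_f$ is an ample divisor on $T$, a closed set which meets $S_f$ in a finite set meets $T$ in dimension at most $1$.

\begin{lemma}\label{lem:C0}
There is a reduced subscheme $C_0\subseteq Y$ of pure codimension $2$, defined over $k$, such that:
\begin{enumerate}[(a)]
\item the singular locus of $C_0$ has dimension at most $d-4$;
\item $C_0\cap S_f$ is finite for every $f$;
\item $\cO_{C_0}$ has a locally free resolution of length $3$, and $\sExt^3(\cO_{C_0},\cO_Y)\cong Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a locally free resolution $P_\bullet\to Q$ over $k$. Since $\sExt^i(Q,\cO_Y)=0$ for $i<d$, we have an exact sequence
$$0\longrightarrow P_0^\vee\longrightarrow P_1^\vee\longrightarrow P_2^\vee\longrightarrow\cG\longrightarrow0,$$
where $\cG$ is locally free outside $\Gamma$ and $\sExt^2(\cG,\cO_Y)\cong Q$. After adding a trivial summand, $\cG$ has rank $r\geq2$. Choose a general $k$-rational $\sigma$ as in Lemma \ref{lem:finite}, with $\cG(m)$ globally generated. By the Bertini theorem for degeneracy loci \cite{Kle74}, $D(\sigma)$ is Cohen--Macaulay of pure codimension $2$, and smooth outside a set of codimension at least $6$ in $Y$. Let $C_0$ be its closure.

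By the Hilbert--Burch theorem, $\cJ=\coker\sigma$ is isomorphic over $Y\setminus\Gamma$ to a twist of $\cI_{C_0}$ by a line bundle. The sheaf $\cJ$ has projective dimension at most $2$, hence depth at least $d-2\geq2$ along $\Gamma$. So both sheaves are the direct images of their restrictions to $Y\setminus\Gamma$, and the isomorphism extends to $Y$. This gives (c), because $\sExt^2(\cJ,\cO_Y)\cong\sExt^2(\cG(m),\cO_Y)\cong Q$.
\end{proof}

We can now characterize $X$ by intersections with $C_0$.

\begin{proposition}\label{prop:flat}
Let $[f]\in X$ and let $S_A$ be a lift of $S_f$. Then $(C_0)_A\cap S_A$ is flat over $A$ if and only if $S_A$ is the pullback of $\cS$ along a morphism $\Spec A\to X$.
\end{proposition}

\begin{proof}
Let $K=[K_3\to K_2\to K_1\to K_0]$ be the pullback to $S_A$ of a locally free resolution of $\cO_{C_0}$. It is exact outside a finite set. We use the acyclicity lemma \cite[Lemma 20.11]{Eis95}: over a local ring of depth $2$, a free complex of length $2$ is exact in positive degrees if its homology in these degrees has finite length. Applied to $K_3\to K_2\to K_1$ on $S_f$, it shows that $K|_{S_f}$ has homology only in degrees $0$ and $1$. Hence the perfect complex $R\Gamma(S_A,K)$ is represented by a map
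$$\varphi:A^a\longrightarrow A^b$$
in cohomological degrees $-1,0$, with entries in the maximal ideal. Its cokernel is the coordinate ring of $(C_0)_A\cap S_A$.

By Grothendieck duality, the dual complex is $R\Gamma(S_A,K^\vee\otimes\omega_{S_A/A})[2]$, where $\omega_{S_A/A}$ is invertible. The top cohomology sheaf of $K^\vee$ is $Q\otimes\cO_{S_A}$. It has finite support, so $\coker\varphi^t\cong H^0(Q\otimes\cO_{S_A})$. Each of $\coker\varphi$ and $\coker\varphi^t$ is flat if and only if $\varphi=0$. We conclude by Lemma \ref{lem:Q}.
\end{proof}

\section{Derivations and fields of definition}\label{sec:der}

In this section we turn the hypotheses on $Y$ and $k$ into a statement of linear algebra over $\QQ$. We fix $\cL=\cO(m)$ and write
$$V=H^0(Y,\cL),\qquad R=H^0(Y,\cL^2).$$
Here $m$ is so large that $\Sym^2V\to R$ is onto, its kernel generates the homogeneous ideal of $Y$, the sheaf $\cI_{C_0}\otimes\cL^2$ is globally generated, and Lemma \ref{lem:finite} holds for $\cG=\cO^{\oplus2}$ with the twists $m$ and $2m$. Let $x_0,\dots,x_N$ be a $k$-rational basis of $V$, and let $q_1,\dots,q_e\in k[x_0,\dots,x_N]$ be a basis of the quadrics through $Y$.

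\begin{lemma}\label{lem:der}
Let $B\subseteq k$ be a finitely generated $\QQ$-algebra containing the coefficients of the $q_i$. Let $D:B\to\CC$ be a derivation, acting on polynomials through their coefficients. Let $\xi$ be an endomorphism of $V$, acting on $\Sym V$ as a derivation. If all $D(q_i)+\xi(q_i)$ vanish on $Y$, then $D=0$ and $\xi$ is a scalar.
\end{lemma}

\begin{proof}
The inclusion $B\subseteq\CC$ is a point $b_0$ of $\Spec(B\otimes_\QQ\CC)$ lying over the generic point of $\Spec B$. It is a smooth point, and $D$ is a tangent vector there. On a Zariski neighborhood $U$ of $b_0$ we have the morphism
$$\alpha:\GL(V)\times U\longrightarrow\Gr(e,\Sym^2V),\qquad(g,b)\longmapsto g\langle q_1(b),\dots,q_e(b)\rangle.$$
The rank of $d\alpha$ does not depend on $g$. It is constant near $b_0$, because $\alpha$ is defined over $\QQ$ and $b_0$ is generic over $\QQ$. So near $(1,b_0)$ the fiber of $\alpha$ is a manifold with tangent space $\ker d\alpha$. This kernel contains $(\xi,D)$.

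Suppose that $D(\lambda)\neq0$ for some $\lambda\in B$. Then $\lambda$ is not constant on some irreducible component of the fiber, so it takes a value $c\in\QQ$ at a point $(g,b)$ of the fiber. The quadrics $q_i(b)$ define a variety isomorphic to $Y$. Their coefficients lie in the subring $b(B)\subseteq\CC$, which is a quotient of $B/(\lambda-c)$. As $\lambda\neq c$, this subring has smaller transcendence degree than $B$, contrary to the choice of $k$.

Hence $D=0$, and $\xi$ induces a vector field on $Y$, which must vanish. As $Y$ is irreducible and spans the projective space, $\xi$ is a scalar.
\end{proof}

For a $\QQ$-subspace $V_0\subseteq V$, we denote by $V_0V_0\subseteq R$ the $\QQ$-span of all products. A map from a $\QQ$-subspace to the ambient complex vector space is called \emph{scalar} if it is multiplication by a complex number.

\begin{lemma}\label{lem:V0}
Let finitely many $k$-rational elements of $R$ be given. There is a finite dimensional $\QQ$-subspace $V_0$ of $k$-rational sections, spanning $V$ over $\CC$, such that $V_0V_0$ contains the given elements and the following holds. If $\xi:V_0\to V$ is $\QQ$-linear, and $gh\mapsto g\xi(h)+h\xi(g)$ defines a $\QQ$-linear map $V_0V_0\to R$, then $\xi$ is scalar.
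\end{lemma}

\begin{proof}
Write the given elements as quadratic forms in the $x_i$ over $k$. Let $\lambda_1,\dots,\lambda_n$ be their coefficients together with those of the $q_i$, and let $B=\QQ[\lambda_1,\dots,\lambda_n]$. Choose $a\geq1$ such that the ideal of relations among the $\lambda_j$ is generated in degrees at most $a$. Let $B_0\subseteq B$ be the $\QQ$-span of the monomials of degree at most $a$, and put $V_0=\bigoplus B_0x_i$.

For $\lambda\in B_0$, the relation $(\lambda x_i)x_j=x_i(\lambda x_j)$ shows that the rational function $(\xi(\lambda x_i)-\lambda\xi(x_i))/x_i$ does not depend on $i$. It is thus regular on $Y$, hence a constant $D(\lambda)$:
$$\xi(\lambda x_i)=\lambda\xi(x_i)+D(\lambda)x_i.$$
If $\lambda,\lambda',\lambda\lambda'\in B_0$, then the relation $(\lambda x_0)(\lambda'x_0)=(\lambda\lambda'x_0)x_0$ gives $D(\lambda\lambda')=\lambda D(\lambda')+\lambda'D(\lambda)$. So $D$ is given by the chain rule on polynomials of degree at most $a$ in the $\lambda_j$. By the choice of $a$, it extends to a derivation $B\to\CC$. Finally, the relations $q_i=0$ say that $D(q_i)+\xi(q_i)$ vanishes on $Y$, where $\xi$ is extended $\CC$-linearly from the basis $x_0,\dots,x_N$. We conclude by Lemma \ref{lem:der}.
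\end{proof}

Let $V_0$ be as in the lemma and put $L=V_0V_0$. We say that a $\QQ$-linear map $\theta:L\to R$ is \emph{compatible} with a pair $(g_1,g_2)$ in $V_0$ if
$$h'\theta(g_1h)=h\theta(g_1h')\quad\text{on }V(g_1,g_2)\text{ for all }h,h'\in V_0.$$

\begin{proposition}\label{prop:alg}
If $\theta$ is compatible with all pairs in $V_0$ which lie in some dense open subset of $V\oplus V$, then $\theta$ is scalar.
\end{proposition}

\begin{proof}
Put $\widetilde V=V_0\otimes_\QQ\CC$, and write $g\mapsto\bar g$ for the surjection $\widetilde V\to V$. Let $\beta:\Sym^2\widetilde V\to R$ be the $\CC$-linear extension of $(g,h)\mapsto\theta(gh)$. The variety
$$\{(g_1,g_2,p)\in\widetilde V\times\widetilde V\times Y\mid\bar g_1(p)=\bar g_2(p)=0\}$$
is a vector bundle over $Y$ and dominates $\widetilde V\times\widetilde V$. The points lying over the given pairs are therefore dense in it. Hence $\bar h'\beta(g,h)=\bar h\beta(g,h')$ holds at $p$ whenever $\bar g(p)=0$. In particular, $\beta(g,h)$ vanishes at each common zero of $\bar g$ and $\bar h$.

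This means that the map $\Sym^2\widetilde V\otimes\cO_Y\to\cL^2$ given by $\beta$ kills $\Sym^2\cK$, where $\cK=\ker(\widetilde V\otimes\cO_Y\to\cL)$. The quotient by $\Sym^2\cK$ is identified with $\widetilde V\otimes\cL$ by $gh\mapsto g\otimes\bar h+h\otimes\bar g$. So $\beta(g,h)=\bar g\xi(h)+\bar h\xi(g)$ for a linear map $\xi:\widetilde V\to V$. By Lemma \ref{lem:V0}, $\xi|_{V_0}$ is scalar, and hence so is $\theta$.
\end{proof}

\section{Rigid configurations and Hilbert schemes}\label{sec:rigid}

We now enlarge $C_0$ to a rigid subscheme. Let $\VV=R\oplus R$. For a pair $F\in\VV$, we denote its zero scheme by $Z_F$. We write $[F]\subseteq\VV$ for the space of pairs whose entries are linear combinations of the entries of $F$.

\begin{definition}
A \emph{branch} is either $C_0$, or a smooth subscheme of codimension $2$ which is cut out by two sections of $\cL$ or of $\cL^2$ and meets every $S_f$ in a finite set. A \emph{configuration} is a finite set of branches such that the intersection of any two has dimension at most $d-4$ and is disjoint from $T$. Let $Z$ be their reduced union. A \emph{motion} of the configuration is a section $\delta$ of $\sHom(\cI_Z,\cO_Z)$ over $Z\setminus\Phi$, for some finite set $\Phi\subseteq T$.
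\end{definition}

A motion induces a normal vector field $\delta_C$ on the smooth locus $C^{\mathrm{sm}}$ of each branch $C$. Indeed, it does so away from $\Phi$ and the other branches, and these meet $C$ in codimension at least $2$. By the Koszul resolution and \eqref{eqn:van}, a branch $Z_F$ satisfies $H^0(Z_F,\cL^2)^{\oplus2}=\VV/[F]$. Its normal field is thus determined by
$$\delta(F):=\delta_{Z_F}(F)\in\VV/[F].$$

The following local computation is the source of all constraints on a motion.

\begin{lemma}\label{lem:pencil}
Let $p\in Y\setminus T$, and let $F=(f_1,f_2)$ and $G=(g_1,g_2)$ be pairs of functions vanishing at $p$, whose four differentials are independent at $p$. Assume that every branch through $p$ is locally of the form $V(aF+bG)$ with $a,b\in\CC$. Then for each motion $\delta$ there is a vector $v\in T_pY$ which induces $\delta_C(p)$ for all branches $C$ through $p$.
\end{lemma}

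\begin{proof}
The function $q=f_1g_2-f_2g_1$ lies in $\cI_Z$ near $p$. Let $h$ be a function on $Y$ lifting $\delta(q)$, so that $h|_C=dq(\delta_C)$. As $dq$ vanishes along $P=V(F,G)$, so does $h$. The Hessian $\beta$ of $q$ at $p$ has radical $T_pP$, hence $dh_p=\beta(v,-)$ for some $v$. Differentiating $h|_C=dq(\delta_C)$ at $p$ shows that $\delta_C(p)-v$ is $\beta$-orthogonal to $T_pC$. But $T_pC$ is its own orthogonal complement.
\end{proof}

Let $C$ be a branch of a configuration, and let $H\in\VV$ vanish on $C$. We call $(C,H,G)$ a \emph{link} if $Z_G$ and $Z_{G+H}$ are two further branches of the configuration, and Lemma \ref{lem:pencil} applies to $H$ and $G$ at a general point of each component of $C\cap Z_G$. The lemma then gives
\begin{equation}\label{eqn:link}
\delta(G+H)=\delta(G)+\delta_C(H)\quad\text{at all points of }C^{\mathrm{sm}}\cap Z_G.
\end{equation}
If $C=Z_H$, we call the three pairs $G,H,G+H$, taken up to sign, a \emph{triangle}. In this case $Z_G\cap Z_H$ is a reduced complete intersection of codimension $4$. By the Koszul resolution and \eqref{eqn:van}, the pairs vanishing on it form the space $[G]\oplus[H]$. Hence
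\begin{equation}\label{eqn:triangle}
\delta(G+H)\equiv\delta(G)+\delta(H)\mod[G]\oplus[H].
\end{equation}

We will use this as follows. Suppose that values $\theta(F)\in\VV$ are assigned to some pairs, additively on the triangles under consideration. Call $F$ \emph{good} if $\delta(F)\equiv\theta(F)$ modulo $[F]$. Then \eqref{eqn:triangle} implies:
\begin{itemize}
\item[$(\ast)$] Let $H$ lie in a triangle with $G$ and in a triangle with $G'$, where the sum $[H]+[G]+[G']$ is direct. If the other members of both triangles are good, then $H$ is good.
\end{itemize}
Indeed, the error $\delta(H)-\theta(H)$ lies in $([H]+[G])\cap([H]+[G'])=[H]$.

\begin{lemma}\label{lem:add}
Let a configuration be given, and let $G\in\VV$ be general. Each of the following operations yields a configuration in which the old links remain links.
\begin{enumerate}[(a)]
\item Let $C$ be a branch, and let $H\in\VV$ generate $\cI_C$ at the generic points of $C$, with $\dim Z_H=d-2$ and $\dim(Z_H\cap T)\leq1$. Add $Z_G$ and $Z_{G+H}$. Then $(C,H,G)$ is a link.
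\item Let $Z_{H_1},\dots,Z_{H_l}$ be distinct branches. Add $Z_G$ and all $Z_{G+H_i}$. Then each $G,H_i,G+H_i$ is a triangle.
\end{enumerate}
\end{lemma}

\begin{proof}
Each new pair is general on its own. By Bertini's theorem and Lemma \ref{lem:finite} it defines a branch, which meets any finitely many given subvarieties properly, and their smooth loci transversally. We apply this to the old branches, their pairwise intersections and their intersections with $T$. This gives the required conditions between an old and a new branch, and shows that old links persist.

Two new branches meet in $Z_G\cap Z_H$, in $Z_G\cap Z_{H_i}$ or in $Z_{G+H_i}\cap Z_{H_i-H_j}$. In each case the second set is independent of $G$, has dimension $d-2$, and meets $T$ in dimension at most $1$. For $Z_{H_i-H_j}$ this holds because cutting it with the two ample divisors given by $H_i$ produces $Z_{H_i}\cap Z_{H_j}$. So we obtain a configuration.

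Finally, a component of $C\cap Z_G$ lies on no old branch other than $C$. In case (b), with $C=Z_{H_i}$, it does not lie on $Z_{G+H_j}$ for $j\neq i$ either, since it would then lie on $Z_{H_j}$.
\end{proof}

Each new branch brings new parameters, so we need a way to end the construction. It is provided by a $\QQ$-form of $\VV$ all of whose elements are in general position.

\begin{lemma}\label{lem:lattice}
There is a $k$-rational basis of $\VV$ whose $\QQ$-span $\Lambda$ has the following property. For all $\QQ$-linearly independent $F,G,H\in\Lambda$, the scheme $Z_F$ is a branch, it meets $Z_G$ transversally and outside $T$, no component of $Z_F\cap Z_G$ lies on $Z_H$, and the sum $[F]+[G]+[H]$ is direct.
\end{lemma}

\begin{proof}
These conditions hold outside the zero set of a non-zero polynomial $\Delta$ on $\VV^3$. Identify $\VV=\CC^n$ over $k$, and let $K$ be the field generated by the coefficients of $\Delta$. We need an invertible matrix $E$ over $k$ with $\Delta(Ea,Eb,Ec)\neq0$ for all independent $a,b,c\in\QQ^n$. These expressions and $\det E$ are non-zero polynomials over $K$ in the entries of $E$, of degree at most $\max(\deg\Delta,n)$. Choose the entries successively in $\overline\QQ$, each of degree exceeding this bound over the field generated by $K$ and the previous entries. This is possible because these fields are finitely generated. Then none of the polynomials vanishes.
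\end{proof}

\begin{lemma}\label{lem:close}
Every configuration can be enlarged by branches $Z_F$ with $F\in\Lambda$, keeping all links, so that the following holds. For each motion $\delta$ there is a $\QQ$-linear map $\theta:\Lambda\to\VV$ such that $\delta(F)\equiv\theta(F)$ modulo $[F]$ whenever $F\in\Lambda$ defines a branch of the enlarged configuration.
\end{lemma}

\begin{proof}
\textsc{Step 1.} We construct the enlargement. Choose a basis $e_1,\dots,e_n$ of $\Lambda$ of successively general elements. By Lemma \ref{lem:add}(b), we can add branches so that all $e_i,e_j,e_i-e_j$ are triangles. Put $\Lambda_\ZZ=\bigoplus\ZZ e_i$. Let $E\subseteq\Lambda_\ZZ$ be a finite set of pairs defining current branches, which contains all $\pm e_i$ and $e_i-e_j$ with $i\neq j$, and represents every current branch defined by an element of $\Lambda$.

For general $w\in\VV$, the scheme $Z_w$ meets each current branch in dimension at most $d-4$ and outside $T$, and each intersection of two current branches in dimension less than $d-4$. In particular, $w$ is not in the span of two elements of $E$. These conditions are invariant under scaling, so they hold on a non-empty open convex cone $\Omega\subseteq\Lambda\otimes\RR$.

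Write $\sigma_w=\{w,w+e_1,\dots,w+e_n\}$. Choose $u,u'\in\Lambda_\ZZ$ far inside $\Omega$, such that $u,u',e$ are independent for all $e\in E$. Then there is a finite path in $\Lambda_\ZZ$ with steps $\pm e_i$ which passes through
$$u,\quad u',\quad 2u,\quad 2u',\quad u+e,\quad u'+e\qquad(e\in E)$$
and satisfies $\sigma_w\subseteq\Omega$ at each of its vertices $w$. Let $\Sigma$ be the union of these $\sigma_w$, and add the branches $Z_w$ for $w\in\Sigma$. By Lemma \ref{lem:lattice} and the choice of $\Omega$, we obtain a configuration and keep all links.

If $w,w+e\in\Sigma$ and $e\in E$, then $w,e,w+e$ is a triangle. Indeed, $Z_w$ and $Z_e$ are transversal. A component of $Z_w\cap Z_e$ lies on no old branch except $Z_e$, and it lies on a new branch $Z_{w'}$ only if $w'\in\QQ w+\QQ e$.

\textsc{Step 2.} Let $\delta$ be a motion, and choose a representative $a\in\VV$ of $\delta(u)$. Since $[u]\oplus[e_i]=[e_i]\oplus[u+e_i]$, relation \eqref{eqn:triangle} provides representatives $\theta(e_i)$ of $\delta(e_i)$ with $\delta(u+e_i)\equiv a+\theta(e_i)$. Extend $\theta$ linearly and put $c=a-\theta(u)$. We assign the value $\theta(e)$ to $e\in E$, and the value $\theta(w)+c$ to $w\in\Sigma$. Then the $e_i$ and all elements of $\sigma_u$ are good. By $(\ast)$, applied to the triangles with $e_i,e_j$ and with $u+e_i,u+e_j$, all $e_i-e_j$ are good.

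Call two points of $\Sigma$ adjacent if they differ by some $\pm e_i$ or $e_i-e_j$. By $(\ast)$ and Lemma \ref{lem:lattice}, a point is good if it is adjacent to two good points in independent directions. Suppose that $\sigma_w$ is good, and let $j\neq i$. If the path contains $w+e_i$, then $w+e_i+e_j$ is adjacent to $w+e_i$ and $w+e_j$, and $w+2e_i$ is adjacent to $w+e_i$ and $w+e_i+e_j$. So $\sigma_{w+e_i}$ is good. If the path contains $w-e_i$, then $w-e_i+e_j$ is adjacent to $w$ and $w+e_j$, and $w-e_i$ is adjacent to $w$ and $w-e_i+e_j$. So $\sigma_{w-e_i}$ is good.

Hence all of $\Sigma$ is good. The triangles $u,e,u+e$ and $u',e,u'+e$ now show that every $e\in E$ is good. Finally $\delta(2u)=2\delta(u)$ gives $c\in[u]$, and likewise $c\in[u']$. Thus $c=0$.
\end{proof}

The following proposition is the core of the article.

\begin{proposition}\label{prop:rigid}
There is a configuration which contains $C_0$ and has no non-zero motion.
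\end{proposition}

\begin{proof}
We build the configuration in the first two steps, and compute its motions in the third.

\textsc{Step 1.} Let $L_0$ be the $\QQ$-span of a $k$-rational basis of $H^0(\cI_{C_0}\otimes\cL^2)$. Choose $V_0$ as in Lemma \ref{lem:V0} such that $L=V_0V_0$ satisfies $L_0\subseteq L$ and $\Lambda\subseteq L^{\oplus2}$. The $\QQ$-linear maps $L\to R$ form a finite dimensional complex vector space, on which compatibility with a pair is a linear condition. By Proposition \ref{prop:alg}, we can successively choose finitely many general pairs $(g_{j1},g_{j2})$ in $V_0$, for $1\leq j\leq t$, such that only scalar maps are compatible with all of them. Their zero schemes $C_1,\dots,C_t$ form a configuration together with $C_0$. Put $L_j=g_{j1}V_0+g_{j2}V_0$.

For $0\leq j\leq t$, the space $L_j\subseteq L$ generates $\cI_{C_j}\otimes\cL^2$. So $L_j^{\oplus2}$ has a $\QQ$-basis consisting of pairs $H$ to which Lemma \ref{lem:add}(a) applies with $C=C_j$. For each such $H$, we add links $(C_j,H,G)$ with general $G\in\Lambda$ until no non-zero section of $\cL^2$ on $C_j^{\mathrm{sm}}$ vanishes on all the sets $C_j^{\mathrm{sm}}\cap Z_G$. Finitely many links suffice. Indeed, these sections extend to the normalization of $C_j$, so they form a finite dimensional space, and a given non-zero section does not vanish on $C_j^{\mathrm{sm}}\cap Z_G$ for general $G$.

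\textsc{Step 2.} We call the pairs added by Lemma \ref{lem:add} or Lemma \ref{lem:close} \emph{auxiliary}. Choose a basis $F_1,\dots,F_l$ of a complement of $\Lambda$ in $L^{\oplus2}$, scaled so that all auxiliary pairs so far lie in $\Lambda+\bigoplus\ZZ F_i$. The \emph{height} of an element of $\Lambda+\sum n_iF_i$ is $\sum|n_i|$.

Let $H$ be an auxiliary pair of height $b\geq2$. Choose a coset $\pm F_i+\Lambda$ such that $G+H$ has height $b-1$ for $G$ in this coset. Add two triangles $G,H,G+H$ and $G',H,G'+H$, with $G,G'$ general in the coset. We do this once for every auxiliary pair of height at least $2$, including the new ones. The process ends because the heights decrease.

Next, for each $i$, let $H_1,\dots,H_r$ be the auxiliary pairs which lie in $-F_i+\Lambda$ after a possible change of sign. Apply Lemma \ref{lem:add}(b) to them, with a general $G_i\in F_i+\Lambda$. Then apply it to $H_1,\dots,H_r,-G_i$, with a general $G_i'\in F_i+\Lambda$. All new pairs other than $G_i$ and $G_i'$ lie in $\Lambda$. Finally we apply Lemma \ref{lem:close}.

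\textsc{Step 3.} Let $\delta$ be a motion of the resulting configuration, and let $\theta:\Lambda\to\VV$ be given by Lemma \ref{lem:close}. By \eqref{eqn:triangle} for the triangle $G_i,G_i',G_i'-G_i$, there is a representative $\theta(G_i)$ of $\delta(G_i)$ such that $\theta(G_i)+\theta(G_i'-G_i)$ represents $\delta(G_i')$. These values extend $\theta$ to a $\QQ$-linear map $L^{\oplus2}\to\VV$, for which $G_i$, $G_i'$ and all auxiliary pairs of height $0$ are good. By $(\ast)$ and induction on the height, all auxiliary pairs are good.

Now \eqref{eqn:link} and the choice of the links in Step 1 give
$$\delta_{C_j}(H)=\theta(H)|_{C_j^{\mathrm{sm}}}\quad\text{for all }H\in L_j^{\oplus2}\text{ and }0\leq j\leq t.$$
Write $\theta$ as a $2\times2$ matrix of maps $\theta_{ab}:L\to R$. For $f\in L_j$, the restriction of $\theta_{ab}(f)$ to $C_j^{\mathrm{sm}}$ equals $\delta_{C_j}(f)$ if $a=b$, and is zero otherwise. Since $\delta_{C_j}$ is $\cO_Y$-linear, each $\theta_{ab}$ is compatible with all pairs $(g_{j1},g_{j2})$, and is therefore scalar. So $\theta(F)\in[F]$ for all $F$. It follows that $\delta$ induces zero on every auxiliary branch and on every $C_j$. As $Z$ is reduced, $\delta=0$.
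\end{proof}

Together with Proposition \ref{prop:flat}, this yields the statement on Hilbert schemes.

\begin{theorem}\label{thm:hilb}
Every connected projective scheme $X$ defined over $k_Y$ is isomorphic to a connected component of $\Hilb(Y)$ which parametrizes subschemes of codimension $2$.
\end{theorem}

\begin{proof}
Let $Z$ be the union of the configuration in Proposition \ref{prop:rigid}. Near $T$, it is the disjoint union of its branches. For a branch $C\neq C_0$ and a lift $S_A$, the scheme $C_A\cap S_A$ is flat over $A$, since its two equations form a regular sequence on $S_f$. So Proposition \ref{prop:flat} holds with $Z$ in place of $C_0$.

Let $\cS_X$ be the restriction of $\cS$ to $X$, and put $Z_X=Z\times X$. Then $Z_X\cap\cS_X$ is flat over $X$, as this can be tested on Artin algebras. By the exact sequence
$$0\longrightarrow\cO_{Z_X\cup\cS_X}\longrightarrow\cO_{Z_X}\oplus\cO_{\cS_X}\longrightarrow\cO_{Z_X\cap\cS_X}\longrightarrow0,$$
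the union is flat over $X$ and its formation commutes with base change. We obtain a morphism
$$\iota:X\longrightarrow\Hilb(Y),\qquad[f]\longmapsto[Z\cup S_f].$$
Fix $[f]\in X$, and let $\Phi$ be the finite set $Z\cap S_f$. None of $\cO_Z$, $\cO_{S_f}$ and $\cO_{Z\cup S_f}$ has a non-zero section supported on $\Phi$. The same then holds for their flat deformations, so these are determined as subschemes by their restrictions to $Y\setminus\Phi$. In particular, $\iota$ is injective on points with values in any Artin algebra.

Conversely, let $\cZ\subseteq Y_A$ be a flat deformation of $Z\cup S_f$. Outside $\Phi$, it is the disjoint union of a deformation of $Z\setminus\Phi$ and a deformation of $S_f\setminus\Phi$. The first is trivial, by Proposition \ref{prop:rigid} and induction on the length of $A$. The second comes from a lift $S_A$ by Lemma \ref{lem:lift}. Hence $\cZ=Z_A\cup S_A$, since both agree outside $\Phi$ and neither has sections supported on $\Phi$. The map of flat sheaves $\cO_\cZ\to\cO_{Z_A}\oplus\cO_{S_A}$ is injective on the closed fiber, so its cokernel $\cO_{Z_A\cap S_A}$ is flat. By Proposition \ref{prop:flat}, $\cZ$ comes from an $A$-point of $X$.

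Thus $\iota$ is injective and induces isomorphisms of complete local rings, so it is an open immersion. Its image is closed because $X$ is projective.
\end{proof}

\begin{remark}\label{rem:field}
Let $k'\subseteq\CC$ be any algebraically closed field of definition of $Y$. An elliptic curve with $j$-invariant in $k_Y$ is a component of $\Hilb(Y)$, so it can be defined over $k'$. Hence $k_Y\subseteq k'$.
\end{remark}

\section{Stable vector bundles}\label{sec:bundles}

In this section $\cO(1)$ denotes a very ample multiple of the given polarization. We put $h=\cO(1)^d$ and compute degrees and slopes with respect to $\cO(1)$. If $F(m)$ is globally generated, its syzygy sheaf is defined by
\begin{equation}\label{eqn:syz}
0\longrightarrow M_{F(m)}\longrightarrow H^0(F(m))\otimes\cO_Y\longrightarrow F(m)\longrightarrow0.
\end{equation}
We need to know that this operation preserves both stability and deformation spaces for $m\gg0$. Neither principle is new. Stability for line bundles was conjectured in \cite{ELM13}, and was proved for sheaves of rank one by Rekuski \cite{Rek24}; for higher rank see \cite{Syz26}. Deformations of syzygies of vector bundles were treated by Fantechi and Mir\'o-Roig \cite{FM23}. We include proofs, since we need both statements uniformly in families of torsion free sheaves. As in \cite{Rek24}, we start by bounding the sections of globally generated sheaves.

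We write $\eps(G)=h^0(G)-\rk G$. This function is subadditive in short exact sequences.

\begin{lemma}\label{lem:sections}
A globally generated torsion free sheaf $G$ of degree $e$ on $Y$ satisfies
$$\eps(G)\leq e(e+1)^{d-2}(\mu_{\max}(G)+1).$$
\end{lemma}

\begin{proof}
Let $D\in|\cO(1)|$ be general, so that $G|_D$ is again torsion free and globally generated of degree $e$. Since $H^0(G(-j))=0$ for $j>\mu_{\max}(G)$, we have
$$h^0(G)\leq\sum_{0\leq j\leq\mu_{\max}(G)}h^0(G|_D(-j)).$$
For $j\geq1$, the space $H^0(G|_D(-j))$ embeds into the sections of $G|_D$ which vanish at a general point, so its dimension is at most $\eps(G|_D)$. Hence $\eps(G)\leq(\mu_{\max}(G)+1)\eps(G|_D)$. We repeat this, using $\mu_{\max}\leq e$ for the restrictions, until we reach a curve. There $\eps\leq e$, because $\rk G$ general sections generate a trivial subsheaf of colength $e$.
\end{proof}

\begin{lemma}\label{lem:stable}
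Let $F$ range over a bounded family of slope stable torsion free sheaves with fixed Hilbert polynomial. For all $m\gg0$, all the sheaves $M_{F(m)}$ are slope stable.
\end{lemma}

\begin{proof}
Let $r$ and $\mu$ be the rank and slope of $F$. All constants below are uniform in $F$. By boundedness, there is an integer $a$ such that every $F$ embeds in $\cO(a)^{\oplus r}$. The sheaf $M=M_{F(m)}$ has slope $-1/\kappa$, where
$$\kappa=\frac{\eps(F(m))}{\deg F(m)}=\frac{m^{d-1}}{d!}+O(m^{d-2}).$$
Suppose that $M$ is not stable. Choose a saturated $N\subseteq M$ with $0<\rk N<\rk M$ and $\mu(N)=\mu_{\max}(M)$. The sheaf $G=(H^0(F(m))\otimes\cO)/N$ is globally generated. It is an extension of $F(m)$ by $M/N$, hence torsion free. Let $e=-\deg N$ be its degree. As $H^0(N)=0$, we have
$$\eps(G)\geq\rk N\geq\kappa e,\qquad\text{and}\qquad e<\frac{\rk M}{\kappa}=\deg F(m)=O(m).$$
Lemma \ref{lem:sections} gives $e>0$. So $\mu_{\max}(M/N)\leq\mu(N)<0$, and $H^0(G)\to H^0(F(m))$ is injective.

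\textsc{Step 1.} For constants $\eta,c>0$, let $G_0\subseteq G_1\subseteq G$ be the terms of the Harder--Narasimhan filtration collecting the slopes greater than $hm+\mu-c$ and $\eta m$ respectively. We claim that $\eta$ and $c$ can be chosen so that, for $m\gg0$,
\begin{equation}\label{eqn:G0}
G_0\neq0\quad\text{and}\quad\eps(G_0)\geq\kappa\deg G_0.
\end{equation}
For small $\eta$, Lemma \ref{lem:sections} gives $\eps(G/G_1)\leq\frac\kappa2\deg(G/G_1)$. The rank of $G_1$ is at most $e/\eta m$, hence bounded. By the Le Potier--Simpson estimate \cite[Theorem 3.3.1]{HL10}, there is a constant $c_1$ such that a slope semistable sheaf $G'$ of rank within this bound and of slope $ht>0$ satisfies
$$\frac{h^0(G')}{\deg G'}\leq\frac{(t+c_1)^d}{d!\,t}.$$
The right side increases for large $t$. At $t=m+(\mu-c)/h$ it is smaller than $\kappa$, provided that $c$ is a sufficiently large constant and $m\gg0$. This applies to all factors of $G_1/G_0$. Hence $\eps(G/G_0)\leq\kappa'\deg(G/G_0)$ for some $\kappa'<\kappa$, which implies \eqref{eqn:G0}.

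\textsc{Step 2.} Let $r_0=\rk G_0$, and let $F'(m)$ be the image of $G_0$ in $F(m)$. By \eqref{eqn:G0},
$$h^0(F'(m))\geq h^0(G_0)\geq r_0hm^d/d!-O(m^{d-1}).$$
As $F'$ embeds in $\cO(a)^{\oplus\rk F'}$, we get $\rk F'=r_0$, and so $G_0\cong F'(m)$. Put $\gamma=\mu-\mu(F')$, so that $\gamma<c$. We have $\gamma>0$, by stability if $r_0<r$, and by $\deg G_0\leq e<\deg F(m)$ if $r_0=r$. Thus $\gamma\geq1/r^2$.

Cut $Y$ by general hyperplanes down to a curve $C$ of genus $g$. The bundle $F'|_C\subseteq\cO_C(a)^{\oplus r}$ has bounded degree, so all its Harder--Narasimhan slopes are bounded. Hence $h^0(F'|_C(j))$ vanishes for $j<-a$, equals $r_0(hj+\mu-\gamma+1-g)$ for $j$ beyond a uniform bound, and is bounded in between. Summing the restriction sequences $d-1$ times gives
$$\frac{h^0(F'(m))}{r_0}\leq h\binom{m+d-1}{d}+(\mu-\gamma+1-g)\binom{m+d-1}{d-1}+O(m^{d-2}).$$
With $\gamma=0$, the right side is $\chi(F(m))/r+O(m^{d-2})$. Therefore
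$$\frac{\eps(G_0)}{r_0}\leq\frac{\eps(F(m))}{r}-\gamma\frac{m^{d-1}}{(d-1)!}+O(m^{d-2}).$$
On the other hand, \eqref{eqn:G0} says that
$$\frac{\eps(G_0)}{r_0}\geq\kappa(hm+\mu-\gamma)=\frac{\eps(F(m))}{r}-\gamma\frac{m^{d-1}}{d!}+O(m^{d-2}).$$
These inequalities contradict each other for $m\gg0$.
\end{proof}

We call a flat family of slope stable torsion free sheaves on $Y$, parametrized by $X$, \emph{complete} if its members are pairwise non-isomorphic and it is a universal deformation of each of them. At a stable point, the complete local ring of the moduli space pro-represents the deformation functor \cite[Theorem 4.5.1]{HL10}. So the classifying morphism of a complete family is an open immersion. As $X$ is connected and projective, its image is a connected component of the moduli space of Gieseker semistable sheaves.

\begin{lemma}\label{lem:complete}
If $(F_x)_{x\in X}$ is a complete family, then so is $(M_{F_x(m)})_{x\in X}$ for $m\gg0$.
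\end{lemma}

\begin{proof}
For $m\gg0$ the syzygy sheaves form a flat family, and they are stable by Lemma \ref{lem:stable}. Write $F=F_x$ and $M=M_{F(m)}$. By Serre duality and Serre vanishing, $\Ext^i(F(m),\cO_Y)=0$ for $i<d$, uniformly in $x$. Together with $H^1(\cO_Y)=0$, the sequence \eqref{eqn:syz} gives
$$\Hom(M,\cO_Y)=H^0(F(m))^\vee\quad\text{and}\quad\Ext^1(M,\cO_Y)=0.$$
So $F(m)$ is the cokernel of the canonical map $M\to\Hom(M,\cO_Y)^\vee\otimes\cO_Y$, and $M$ determines $F$.

Let $M_A$ be a flat deformation of $M$. By the vanishing of $\Ext^1$, the $A$-module $U=\Hom(M_A,\cO_{Y_A})$ is free and commutes with base change. The canonical map $M_A\to U^\vee\otimes_A\cO_{Y_A}$ is injective on the closed fiber, so its cokernel is a flat deformation $F_A(m)$ of $F(m)$. As $F(m)$ has no higher cohomology, $U^\vee\to H^0(F_A(m))$ is an isomorphism. This construction is therefore inverse to taking syzygies, and the deformation functors of $F$ and $M$ are isomorphic.
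\end{proof}

We can now prove the statement on vector bundles.

\begin{theorem}\label{thm:bundles}
Let $X$ be a connected projective scheme defined over $k_Y$. For every polarization of $Y$, there are vector bundles on $Y\times X$, of arbitrarily large rank, which are families of slope stable bundles on $Y$ and identify $X$ with a connected component of the moduli space of Gieseker semistable sheaves on $Y$.
\end{theorem}

\begin{proof}
We first check that the ideal sheaves of the subschemes in Theorem \ref{thm:hilb} form a complete family. They have rank one, so they are stable. Let $I_A$ be a flat deformation of one of them. Its determinant is trivial because $H^1(\cO_Y)=0$, so $I_A\cong\cO$ outside a set of codimension $2$. This isomorphism extends to a map $I_A\to\cO_{Y_A}$, which is unique up to a unit of $A$. The map is injective on the closed fiber, so it identifies $I_A$ with the ideal of a unique flat family of subschemes. Completeness now follows from Theorem \ref{thm:hilb}.

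We apply Lemma \ref{lem:complete} $d$ times. Each step lowers the projective dimension of the sheaves, unless it is already zero. So the resulting complete family consists of vector bundles. Being flat over $X$, it is locally free on $Y\times X$. Its rank tends to infinity with the last twist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro} and Corollary \ref{cor:ihs}]
Theorems \ref{thm:hilb} and \ref{thm:bundles} show that (a) implies (b) and (d), and (d) implies (c). The Hilbert scheme and the moduli spaces are obtained by base change from the algebraically closed field $k_Y$, and so are their connected components. Hence each of (b) and (c) implies (a).

An irreducible holomorphic symplectic manifold $Y$ is simply connected and has $T_Y\cong\Omega_Y$, so $H^0(T_Y)=H^1(\cO_Y)=0$. The first claim of the corollary follows since $\overline\QQ\subseteq k_Y$. Every deformation type contains a projective member \cite{Huy99}. Spreading it out and specializing gives a member defined over $\overline\QQ$.
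\end{proof}

\begin{remark}\label{rem:sharp}
The theorem fails for K3 surfaces by \cite{Muk84}. It also fails for Calabi--Yau threefolds. There $\Ext^2(E,E)$ is dual to $\Ext^1(E,E)$, so a zero-dimensional component of stable sheaves is a complete intersection, and $\Spec\CC[x,y]/(x,y)^2$ does not occur. If $H^1(\cO_Y)\neq0$, then twisting by line bundles shows that no component of stable bundles is a point. Finally, the Hilbert schemes of $\PP^d$ are connected by chains of rational curves \cite{Har66}, so (a) does not imply (b) for $Y=\PP^d$. We do not know whether (a) implies (d) in that case.
\end{remark}

\begin{remark}\label{rem:RZ}
Question 0.1 of \cite{RZ19} asks whether a variety is, by means of the universal family, a component of a moduli space of sheaves on each of its fine moduli spaces. If connected components are admitted as fine moduli spaces, the answer is negative, even for vector bundles and for two irreducible holomorphic symplectic manifolds $X$ and $Y$. Indeed, let $X$ be defined over $\overline\QQ$, and let $\dim Y\geq4$ and $k_Y\neq\overline\QQ$. Then $X$ is a component on $Y$, but $Y$ is not a component on $X$.

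In the positive direction, two varieties $X$ and $Y$ satisfying the hypotheses of Theorem \ref{thm:intro} are components of moduli spaces of stable bundles on each other if and only if $k_X=k_Y$. We do not know whether a single universal sheaf can serve in both directions.
\end{remark}

\begin{thebibliography}{OG26b}

\bibitem[Eis95]{Eis95} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Grad. Texts in Math. 150, Springer, 1995.

\bibitem[ELM13]{ELM13} L.~Ein, R.~Lazarsfeld and Y.~Mustopa, \emph{Stability of syzygy bundles on an algebraic surface}, Math. Res. Lett. 20 (2013).

\bibitem[FM23]{FM23} B.~Fantechi and R.~M.~Mir\'o-Roig, \emph{Moduli of generalized syzygy bundles}, arXiv:2306.04317.

\bibitem[Har66]{Har66} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966).

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

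\bibitem[Huy99]{Huy99} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).

\bibitem[Kle74]{Kle74} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974).

\bibitem[KRZ24]{KRZ24} A.~Krug, F.~Reede and Z.~Zhang, \emph{A smooth but non-symplectic moduli of sheaves on a hyperk\"ahler variety}, arXiv:2409.08991.

\bibitem[LV13]{LV13} S.~H.~Lee and R.~Vakil, \emph{Mn\"ev--Sturmfels universality for schemes}, Clay Math. Proc. 18 (2013).

\bibitem[Muk84]{Muk84} S.~Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984).

\bibitem[OG26a]{OG26a} K.~G.~O'Grady, \emph{Moduli of sheaves on hyperk\"ahler manifolds}, arXiv:2602.23194.

\bibitem[OG26b]{OG26b} K.~G.~O'Grady, \emph{HK manifolds of Type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[2]}$}, arXiv:2606.03775.

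\bibitem[Rao79]{Rao79} A.~P.~Rao, \emph{Liaison among curves in $\PP^3$}, Invent. Math. 50 (1979).

\bibitem[Ree21]{Ree21} F.~Reede, \emph{Smooth components on special iterated Hilbert schemes}, arXiv:2109.01112.

\bibitem[Rei13]{Rei13} M.~Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory 16 (2013).

\bibitem[Rek24]{Rek24} N.~Rekuski, \emph{Stability of kernel sheaves associated to rank one torsion-free sheaves}, Math. Z. (2024).

\bibitem[RZ19]{RZ19} F.~Reede and Z.~Zhang, \emph{Examples of smooth components of moduli spaces of stable sheaves}, arXiv:1908.00368.

\bibitem[RZ21a]{RZ21a} F.~Reede and Z.~Zhang, \emph{Stability of some vector bundles on Hilbert schemes of points on K3 surfaces}, arXiv:2103.10328.

\bibitem[RZ21b]{RZ21b} F.~Reede and Z.~Zhang, \emph{Stable vector bundles on generalized Kummer varieties}, arXiv:2108.05339.

\bibitem[Syz26]{Syz26} \emph{Stability of syzygy bundles of Gieseker stable sheaves on surfaces}, preprint, arXiv:2612.40463.

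\bibitem[Vak06]{Vak06} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006).

\end{thebibliography}

\end{document}
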